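\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\bmu}{\bar\mu}
\newcommand{\trho}{\tilde\rho}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\He}{He}

\title[Sharp stability of the anisotropic Gaussian isoperimetric inequality]
{Sharp Stability of the Anisotropic Gaussian and Bakry--Ledoux Isoperimetric Inequalities}
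\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quantitative isoperimetric inequality for every uniformly log-concave measure on $\R^n$: the deficit of a set controls its squared distance to a half-space. The estimate is dimension-free, and both the exponent and the dependence on the mass are optimal. The dependence on the mass improves the known bound even for the standard Gaussian measure. For anisotropic Gaussian measures we determine the best stability constant, up to a universal factor, for every matrix and every mass. On weighted Riemannian manifolds we raise the exponent in the estimate of Mai and Ohta from less than $1/9$ to $1/2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\gamma$ be the standard Gaussian measure on $\R^n$, and set
$$\varphi(t)=\frac{e^{-t^2/2}}{\sqrt{2\pi}},\qquad \Phi(t)=\int_{-\infty}^t\varphi,\qquad I=\varphi\circ\Phi^{-1}.$$
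By the theorem of Borell \cite{Bor} and Sudakov--Tsirelson \cite{ST}, a set of Gaussian mass $m$ has Gaussian perimeter at least $I(m)$. Carlen--Kerce \cite{CK} showed that only half-spaces attain this value.

The inequality extends to a much larger class of measures. A probability measure $\mu=e^{-V}dx$, with $V:\R^n\to(-\infty,+\infty]$, is called {\bf $\kappa$-uniformly log-concave} if $V-\kappa|x|^2/2$ is convex, where $\kappa>0$. Let $\Omega$ be the interior of $\{V<\infty\}$. The {\bf perimeter} and the {\bf deficit} of a set $E$ are
$$P_\mu(E)=\int_{\partial^*E\cap\Omega}e^{-V}\,d\mathcal H^{n-1},\qquad \delta_\mu(E)=\frac{P_\mu(E)}{\sqrt\kappa}-I(\mu(E)).$$
The Bakry--Ledoux inequality \cite{BL} says that $\delta_\mu(E)\ge0$. A basic example is the {\bf anisotropic Gaussian measure}
$$d\gamma_A=\frac{\sqrt{\det A}}{(2\pi)^{n/2}}\,e^{-\la Ax,x\ra/2}\,dx,$$
where $A$ is symmetric positive definite and $\kappa$ is its smallest eigenvalue $\lambda_1$. Yeh (\cite{Yeh}, Theorem 1.1) proved that a set with $0<\gamma_A(E)<1$ has zero deficit exactly when it is equivalent to a half-space whose normal lies in $\ker(A-\lambda_1)$. (The perimeter in \cite{Yeh} is $\sqrt{2\pi}$ times ours.) A rigidity theorem for smooth weighted manifolds is due to Morgan (\cite{Mor}, Theorem 18.7).

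We ask how close a set with small deficit must be to a half-space. For $\mu=\gamma$, this was studied by Cianchi--Fusco--Maggi--Pratelli \cite{CFMP}, Mossel--Neeman \cite{MN} and Eldan \cite{Eld}. The best result known to us is that of Barchiesi--Brancolini--Julin \cite{BBJ}. For $\gamma(E)=m=\Phi(s)$ they proved
\begin{equation}\label{eq:BBJ}
I(m)-\Big|\int_Ex\,d\gamma\Big|\le C(1+s^2)\,\delta_\gamma(E),\qquad
\min_H\gamma(E\Delta H)^2\le C(1+s^2)\,I(m)\,\delta_\gamma(E),
\end{equation}
where $H$ runs over half-spaces of mass $m$. The first estimate has the optimal dependence on $s$, and the second is deduced from it. For general measures, Mai--Ohta \cite{MO} bounded the distance from $E$ to a sublevel or superlevel set of a certain Lipschitz function by $C(m,\ep)\,\delta^{(1-\ep)/(9-3\ep)}$, provided $m\ne1/2$. Our main result is the following.

\begin{theorem}\label{thm:main}
There is a universal constant $C$ with the following property. Let $n\ge1$, let $\mu$ be $\kappa$-uniformly log-concave on $\R^n$, and let $E$ be a measurable set with $\mu(E)=m=\Phi(s)\in(0,1)$ and $P_\mu(E)<\infty$. Then there is a half-space $H=\{\la x,\omega\ra>t\}$, with $|\omega|=1$ and $\mu(H)=m$, such that
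\begin{equation}\label{eq:main}
\mu(E\Delta H)^2\le C\,I(m)\,\delta_\mu(E).
\end{equation}
Moreover, the inner unit normal $\nu^E$ satisfies
\begin{equation}\label{eq:normal}
\frac1{\sqrt\kappa}\int_{\partial^*E\cap\Omega}\min\Big\{|\nu^E-\omega|,\frac1{1+|s|}\Big\}^2e^{-V}d\mathcal H^{n-1}\le C\,\delta_\mu(E).
\end{equation}
\end{theorem}

No smoothness, symmetry or smallness is assumed. The exponent $2$ in \eqref{eq:main} is optimal already for $\gamma$ (see \cite{CFMP}). The factor $I(m)$ is optimal for every $m$, up to the value of $C$ (see Example \ref{ex:two}). For $\mu=\gamma$, inequality \eqref{eq:main} removes the factor $1+s^2$ from the second estimate in \eqref{eq:BBJ}, and \eqref{eq:normal} implies the first.

For $\gamma_A$, a half-space need not be a minimizer, so we also want to control the distance to the minimizers found in \cite{Yeh}. Let $\mathcal M(A,m)$ be the family of half-spaces of $\gamma_A$-mass $m$ with normal in $\ker(A-\lambda_1)$. Define the {\bf relative gap}
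$$g(A)=1-\frac{\lambda_1}{\lambda_2},$$
where $\lambda_2$ is the smallest eigenvalue of $A$ strictly larger than $\lambda_1$. If there is none, set $g(A)=1$.

\begin{theorem}\label{thm:aniso}
Let $A$ be symmetric positive definite and let $m\in(0,1)$. Let $K(A,m)$ be the largest constant such that
$$\frac{P_{\gamma_A}(E)}{\sqrt{\lambda_1}}\ge I(m)+K(A,m)\min_{H\in\mathcal M(A,m)}\gamma_A(E\Delta H)^2$$
for every measurable set $E$ with $\gamma_A(E)=m$. Then, for a universal constant $c>0$,
$$c\,\frac{g(A)}{I(m)}\le K(A,m)\le2\,\frac{g(A)}{I(m)}.$$
\end{theorem}

Our last result is in the setting of \cite{MO}. Let $M$ be a complete connected Riemannian manifold of dimension at least two, without boundary. Let $\mu=e^{-V}d\mathrm{vol}$ be a probability measure, with $V$ smooth and $\mathrm{Ric}+\nabla^2V\ge1$. Here $P_\mu(E)$ is the infimum of $\liminf_j\int|\nabla g_j|\,d\mu$ over Lipschitz functions $g_j\to\chi_E$ in $L^1(\mu)$. Half-spaces are replaced by superlevel sets of a {\bf guiding function} of $E$, that is, a maximizer of $\int u\,(\chi_E-\mu(E))\,d\mu$ among $1$-Lipschitz functions $u$.

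\begin{theorem}\label{thm:manifold}
Let $E\subset M$ be a Borel set with $\mu(E)=m\in(0,1)$, let $u$ be a guiding function of $E$, and choose $t$ with $\mu(u>t)=m$. Then
$$\mu\big(E\Delta\{u>t\}\big)\le C(m)\sqrt{P_\mu(E)-I(m)},$$
where $C(m)$ depends only on $m$.
\end{theorem}

We do not optimize the universal constants, nor the dependence on $m$ in Theorem \ref{thm:manifold}.

To prove Theorem \ref{thm:main}, we smooth $\chi_E$ with Gaussian noise and study $\Phi^{-1}$ of the result. This idea comes from \cite{BL,CK,MN}. We use it in the form of Gaussian localization, the fixed-time version of Eldan's stochastic localization (see \cite{KL}), and we measure the localized sets by their barycenters as in \cite{Eld}. Testing a second variation against the components of the normal is the key idea of \cite{BBJ}, where it is applied to exact minimizers of a penalized problem. Our main new tool is a substitute for the second variation that holds for every set of small deficit. It is a Poincar\'e inequality with an additive error (Proposition \ref{prop:poincare}).

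Section \ref{sec:background} fixes notation and proves two estimates for barycenters. Theorem \ref{thm:main} is proved in Section \ref{sec:main}. Section \ref{sec:aniso} contains the examples and the proof of Theorem \ref{thm:aniso}, and Section \ref{sec:manifold} treats manifolds.

\section{Background and Notation}\label{sec:background}

\subsection{Notation and the Gaussian profile}

The letter $C$ denotes a universal constant whose value may vary. For sets of finite perimeter we refer to \cite{Mag}. If $E$ does not have locally finite perimeter in $\Omega$, we set $P_\mu(E)=\infty$. Otherwise $D\chi_E=\nu^E|D\chi_E|$ in $\Omega$, and we call
$$\sigma=e^{-V}\mathcal H^{n-1}|_{\partial^*E\cap\Omega}$$
the {\bf boundary measure} of $E$. Its total mass is $P_\mu(E)$. We write $x_\omega=\la x,\omega\ra$. The total mass of a measure $\rho$ is $|\rho|$, and $|D\xi|$ is the Hilbert--Schmidt norm of the Jacobian of $\xi$.

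We will use the standard tail bounds
\begin{equation}\label{eq:mills}
\frac{\varphi(t)}{1+t}\le\Phi(-t)\le\frac{3\varphi(t)}{1+t}\qquad(t\ge0).
\end{equation}
Every nonnegative concave function $F$ on $(0,1)$ satisfies
\begin{equation}\label{eq:concave}
F(v')\le\max\Big\{\frac{v'}v,\frac{1-v'}{1-v}\Big\}F(v).
\end{equation}
The profile $I$ vanishes at $0$ and $1$, is symmetric about $1/2$, and solves $I''=-1/I$. By concavity, $I(m+t(v-m))\ge(1-t)I(m)$ for $t\in[0,1]$. Taylor's formula with integral remainder therefore gives
\begin{equation}\label{eq:taylor}
I(v)\ge I(m)+I'(m)(v-m)-\frac{(v-m)^2}{I(m)}\qquad(0\le v\le1).
\end{equation}

\subsection{Known results}

\begin{theorem}\label{thm:known}
Let $\mu$ be $\kappa$-uniformly log-concave on $\R^n$.
\begin{enumerate}
\item {\rm(Brascamp--Lieb \cite{BrL})} The image of $\mu$ under the orthogonal projection onto a subspace is $\kappa$-uniformly log-concave on that subspace.
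\item {\rm(Caffarelli \cite{Caf}, see also \cite{FGP})} We have $\mu=T_\#\gamma$, where $T$ is the gradient of a convex function and is $\kappa^{-1/2}$-Lipschitz.
\item {\rm(Bobkov \cite{Bob97}, Bakry--Ledoux \cite{BL})} For locally Lipschitz $g:\R^n\to[0,1]$,
$$I\Big(\int g\,d\mu\Big)\le\int\sqrt{I(g)^2+\kappa^{-1}|\nabla g|^2}\,d\mu.$$
\item Let $\kappa=1$. If $\mu(F)\ge\Phi(t)$, then the $r$-neighborhood of $F$ has measure at least $\Phi(t+r)$. If $g$ is locally Lipschitz with median $\lambda$, then $\int|g-\lambda|\,d\mu\le2\int|\nabla g|\,d\mu$.
\end{enumerate}
\end{theorem}

Parts (3) and (4) follow from their Gaussian cases by (2), so they need no regularity of $V$.

We also need two classical Gaussian identities. If $Z,Z_r$ are jointly Gaussian standard vectors with cross-covariance $r\,\mathrm{Id}$, and $F_1,F_2$ are Lipschitz, then
\begin{equation}\label{eq:cov}
\Cov_\gamma(F_1,F_2)=\int_0^1\E\la\nabla F_1(Z),\nabla F_2(Z_r)\ra\,dr.
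\end{equation}
The Hermite polynomials $\He_j=(-1)^j\varphi^{(j)}/\varphi$ form an orthogonal basis of $L^2(\varphi\,dt)$ with squared norms $j!$. Mehler's formula gives
\begin{equation}\label{eq:mehler}
\sum_{j\ge0}\frac{\tau^j}{j!}\He_j(t)^2=\frac{1}{\sqrt{1-\tau^2}}\exp\Big(\frac{\tau t^2}{1+\tau}\Big)\qquad(0\le\tau<1).
\end{equation}

\subsection{Approximation by smooth functions}

\begin{lemma}\label{lem:approx}
Let $\mu$ be $\kappa$-uniformly log-concave and $P_\mu(E)<\infty$. There are smooth Lipschitz functions $g_j:\R^n\to[0,1]$ with $g_j\to\chi_E$ in $L^1(\mu)$,
$$\limsup_j\int|\nabla g_j|\,d\mu\le P_\mu(E),\qquad\int\nabla g_j\,d\mu\to\int\nu^E\,d\sigma.$$
\end{lemma}

\begin{proof}
Fix a smooth probability density $\eta$ with compact support in $\Omega$. For $\lambda\in(1/2,1)$ let
$$g_\lambda(x)=\int\chi_E(\lambda x+(1-\lambda)z)\,\eta(z)\,dz.$$
This function is smooth and Lipschitz, and $g_\lambda\to\chi_E$ in $L^1(\mu)$ as $\lambda\to1$. Since $\Omega$ is convex, Fubini's theorem gives
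$$\int\nabla g_\lambda\,d\mu=\int_\Omega w_\lambda\,dD\chi_E,\qquad\int|\nabla g_\lambda|\,d\mu\le\int_\Omega w_\lambda\,d|D\chi_E|,$$
where
$$w_\lambda(x')=\lambda^{1-n}\int e^{-V((x'-(1-\lambda)z)/\lambda)}\,\eta(z)\,dz.$$
We have $w_\lambda\to e^{-V}$ pointwise on $\Omega$. If $x'=\lambda x+(1-\lambda)z$ with $z\in\operatorname{spt}\eta$, convexity gives $V(x')\le V(x)+\sup_{\operatorname{spt}\eta}V-\inf V$. Thus $w_\lambda$ is bounded by a fixed multiple of $e^{-V}$, and dominated convergence applies.
\end{proof}

Together with Theorem \ref{thm:known} (3), the lemma yields $P_\mu(E)\ge\sqrt\kappa\,I(\mu(E))$ for our definition of perimeter.

\subsection{Two estimates for barycenters}

In this subsection $\mu$ is $\kappa$-uniformly log-concave and $\omega\in\Sph^{n-1}$.

\begin{lemma}[Barycenter and normal]\label{lem:normal}
If $P_\mu(E)<\infty$, then
$$\frac16\int|\nu^E-\omega|^2\,d\sigma\le P_\mu(E)-\kappa\Cov_\mu(\chi_E,x_\omega).$$
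\end{lemma}

\begin{proof}
Let $B_1,B_2$ be symmetric matrices with $0\le B_i\le\mathrm{Id}$, and let $|e|=1$. Since $B_1^2\le B_1$, we have $|e-B_1e|^2\le1-|B_1e|^2$, and likewise for $B_2$ and $\omega$. Hence
$$2-2\la B_1e,B_2\omega\ra\ge|e-B_1e|^2+|B_1e-B_2\omega|^2+|B_2\omega-\omega|^2\ge\tfrac13|e-\omega|^2.$$
That is, $\la B_1e,B_2\omega\ra\le\frac23+\frac13\la e,\omega\ra$.

Let $T$ be the map in Theorem \ref{thm:known} (2). Almost everywhere, $\sqrt\kappa\,DT$ is a matrix of the above type. Applying \eqref{eq:cov} to $g_j\circ T$ and $\la T,\omega\ra$, with $g_j$ from Lemma \ref{lem:approx}, we obtain
$$\kappa\Cov_\mu(g_j,x_\omega)\le\int\Big(\frac23|\nabla g_j|+\frac13\la\nabla g_j,\omega\ra\Big)d\mu.$$
Let $j\to\infty$ and use $\frac23+\frac13\la\nu^E,\omega\ra=1-\frac16|\nu^E-\omega|^2$.
\end{proof}

For a measurable set $F$, define the {\bf barycenter deficit} in the direction $\omega$ by
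$$\beta_\mu(F)=I(\mu(F))-\sqrt\kappa\,\Cov_\mu(\chi_F,x_\omega).$$
For $\mu=\gamma$, an estimate like part (2) of the next lemma appears in \cite{BBJ}.

\begin{lemma}[Barycenter and half-spaces]\label{lem:beta}
For $v\in(0,1)$, let $H_v$ be the half-space of the form $\{x_\omega>t\}$ with mass $v$.
\begin{enumerate}
\item The function $v\mapsto\beta_\mu(H_v)$ is nonnegative and concave.
\item If $\mu(F)=v$, then $\beta_\mu(H_v)\le\beta_\mu(F)$ and $\mu(F\Delta H_v)\le4\sqrt{I(v)\beta_\mu(F)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Theorem \ref{thm:known} (1) and (2), $\sqrt\kappa\,x_\omega$ has the law of $S(Z)$, where $Z$ is standard normal and $S$ is nondecreasing and $1$-Lipschitz. Then $R(z)=z-S(z)$ is nondecreasing, and
$$\beta_\mu(H_v)=\int_{1-v}^1\big(R(\Phi^{-1}(t))-\E R(Z)\big)\,dt.$$
This function of $v$ has a nonincreasing derivative and vanishes at $0$ and $1$.

(2) Among sets of mass $v$, the set $H_v$ maximizes $\int_Fx_\omega\,d\mu$. This proves the first claim, and shows that $\beta_\mu\ge0$ for every set. Let $2\alpha=\mu(F\Delta H_v)$. Since $\chi_F+\chi_{H_v}=\chi_{F\cup H_v}+\chi_{F\cap H_v}$,
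$$2I(v)-2\beta_\mu(F)\le\sqrt\kappa\,\Cov_\mu(\chi_F+\chi_{H_v},x_\omega)\le I(v+\alpha)+I(v-\alpha).$$
For $|t|\le\alpha$ we have $I(v+t)\le I(v+t)+I(v-t)\le2I(v)$. Therefore
\[2\beta_\mu(F)\ge\int_{-\alpha}^\alpha\frac{\alpha-|t|}{I(v+t)}\,dt\ge\frac{\alpha^2}{2I(v)}.\qedhere\]
\end{proof}

\section{Stability for Uniformly Log-Concave Measures}\label{sec:main}

By scaling and by passing to the complement, we assume throughout this section that $\kappa=1$ and $m=\mu(E)=\Phi(s)\le1/2$. We write
$$P=P_\mu(E),\qquad\delta=P-I(m),\qquad\ell=\frac1{1+|s|},\qquad[z]=\min\{|z|,\ell\}\quad(z\in\R^n).$$
Note that $[z+z']\le[z]+[z']$, and that $\ell I(m)\le m\le3\ell I(m)$ by \eqref{eq:mills}.

\subsection{Gaussian localization}

Let $a\in(0,1)$, $b=\sqrt{1-a^2}$ and $k=a/b$. Let $X\sim\mu$ and $G\sim\gamma$ be independent, and let $\bmu$ be the law of $Y=aX+bG$. By Theorem \ref{thm:known} (1), applied to $\mu\otimes\gamma$, the measure $\bmu$ is $1$-uniformly log-concave. The conditional law of $X$ given $Y=y$ is
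$$d\mu^y(x)\propto e^{-|y-ax|^2/(2b^2)}\,d\mu(x).$$
It is $b^{-2}$-uniformly log-concave, since $1+k^2=b^{-2}$. If $\sigma^y$ is the boundary measure of $E$ with respect to $\mu^y$, then for Borel functions $F\ge0$,
\begin{equation}\label{eq:fubini}
\iint F(x,y)\,d\sigma^y(x)\,d\bmu(y)=\int\E F(x,ax+bG)\,d\sigma(x).
\end{equation}

Define the smooth functions
$$f(y)=\mu^y(E)\in(0,1),\qquad h=\Phi^{-1}(f),\qquad p=\nabla h/k.$$
Then $\int f\,d\bmu=m$. Differentiation gives $\nabla f=ab^{-2}\Cov_{\mu^y}(\chi_E,x)$, so that
\begin{equation}\label{eq:p}
I(f)\,p=b^{-1}\Cov_{\mu^y}(\chi_E,x),\qquad\beta_{\mu^y}(E)=I(f)\big(1-\la p,\omega\ra\big)
\end{equation}
for every direction $\omega$. In particular $|p|\le1$ by Lemma \ref{lem:beta}, and $h$ is $k$-Lipschitz.

We compare the two measures
$$d\rho=b^{-1}I(f)\,d\bmu,\qquad d\trho=P_{\mu^y}(E)\,d\bmu(y).$$
The Bakry--Ledoux inequality for $\mu^y$ gives $\rho\le\trho$, and \eqref{eq:fubini} gives $|\trho|=P$.

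\begin{lemma}[Recovering the normal after adding noise]\label{lem:noise}
We have $I(m)\le|\rho|\le P$, and
\begin{gather}
|\trho|-|\rho|+\frac{a^2}2\int(1-|p|^2)\,d\rho\le\delta,\label{eq:slack}\\
\int\E|\nu^E(x)-p(ax+bG)|^2\,d\sigma(x)\le\frac{28\,\delta}{a^2}.\label{eq:recover}
\end{gather}
\end{lemma}

\begin{proof}
Theorem \ref{thm:known} (3), applied to $f$ and $\bmu$, gives
$$I(m)\le\int\sqrt{b^2+a^2|p|^2}\,d\rho\le|\rho|-\frac{a^2}2\int(1-|p|^2)\,d\rho.$$
This proves the bounds on $|\rho|$ and \eqref{eq:slack}. It follows that
$$\int(1-|p|)\,d\trho\le P-\int|p|\,d\rho\le\frac{2\delta}{a^2}.$$
Let $e(y)=p(y)/|p(y)|$, with a fixed unit vector as value where $p=0$. By Lemma \ref{lem:normal} for $\mu^y$ and \eqref{eq:p},
$$\frac16\iint|\nu^E(x)-e(y)|^2\,d\sigma^y(x)\,d\bmu(y)\le P-\int|p|\,d\rho\le\frac{2\delta}{a^2}.$$
Since $|\nu^E-p|^2\le2|\nu^E-e|^2+2(1-|p|)$, inequality \eqref{eq:recover} follows from \eqref{eq:fubini}.
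\end{proof}

From now on we fix
$$a=\frac17,\qquad b^2=\frac{48}{49},\qquad k^2=\frac1{48}.$$

\begin{lemma}[A slowly varying vector field]\label{lem:xi}
There is a smooth map $\xi:\R^n\to\R^n$ with
$$\int\big(|\xi-p|^2+|D\xi|^2\big)\,d\rho\le C\delta.$$
\end{lemma}

\begin{proof}
Let $p'$ be the field defined like $p$, but with parameter $a^2$ in place of $a$. Let $G'$ be an independent copy of $G$. The vector $a(ax+bG)+bG'$ has the law of $a^2x+\sqrt{1-a^4}\,G$. Using \eqref{eq:recover} for both parameters, the triangle inequality and \eqref{eq:fubini}, we get
$$\int\E|p'(ay+bG')-p(y)|^2\,d\trho(y)\le C\delta.$$
Set $\xi(y)=\E p'(ay+bG')$. Then $\partial_j\xi(y)=k\,\E[p'(ay+bG')G'_j]$. Bessel's inequality for the orthonormal family $1,G'_1,\dots,G'_n$ gives
$$|\xi(y)-p(y)|^2+k^{-2}|D\xi(y)|^2\le\E|p'(ay+bG')-p(y)|^2.$$
Integrate this against $\rho\le\trho$.
\end{proof}

\subsection{A Poincar\'e inequality with an error term}

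To deduce that $\xi$ is almost constant, we need a quantitative form of connectedness for $\rho$. We obtain it by writing $f$ as an average of competitors in Bobkov's inequality.

\begin{proposition}\label{prop:poincare}
Assume that $\delta\le I(m)$. Let $g:\R^n\to[-1,1]$ be locally Lipschitz, and let $\bar g$ be its mean with respect to $\rho$. Then
$$\int(g-\bar g)^2\,d\rho\le3\int|\nabla g|^2\,d\rho+\frac{500\,\delta}{\ell^2}.$$
\end{proposition}

\begin{proof}
Let $r=\ell(g-\bar g)/10$ and $\tau=\ell^2/25$. Then $\int r\,d\rho=0$ and $r^2\le\tau\le1/25$. For $z\in\R$ define
$$h_z=\frac{h+rz}{\sqrt{1-r^2}},\qquad m_z=\int\Phi(h_z)\,d\bmu,$$
and let $Z$ be a standard normal variable. We estimate $\E I(m_Z)$ from both sides.

\medskip\noindent{\bf Step 1}: The upper bound. Fix $y$ and put $w=(z+rh)/\sqrt{1-r^2}$. Direct computation gives
$$\varphi(h_z)\varphi(z)\,dz=\sqrt{1-r^2}\,\varphi(h)\varphi(w)\,dw,\qquad\nabla h_z=\frac{\nabla h}{\sqrt{1-r^2}}+\frac{w\,\nabla r}{1-r^2}.$$
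By Jensen's inequality and $1+|\nabla h|^2\le b^{-2}$,
\begin{align*}
\E\Big[\varphi(h_Z)\sqrt{1+|\nabla h_Z|^2}\Big]
&=\varphi(h)\int\Big(1-r^2+\Big|\nabla h+\frac{w\,\nabla r}{\sqrt{1-r^2}}\Big|^2\Big)^{1/2}\varphi(w)\,dw\\
&\le\varphi(h)\Big(b^{-2}-r^2+\frac{|\nabla r|^2}{1-r^2}\Big)^{1/2}\\
&\le\frac{\varphi(h)}b\Big(1+\frac{b^2}2\Big(\frac{25}{24}|\nabla r|^2-r^2\Big)\Big).
\end{align*}
Apply Theorem \ref{thm:known} (3) to each $\Phi(h_z)$ and average over $z$. Since $|\rho|\le I(m)+\delta$,
\begin{equation}\label{eq:upper}
\E I(m_Z)\le I(m)+\delta+\frac{b^2}2\int\Big(\frac{25}{24}|\nabla r|^2-r^2\Big)d\rho.
\end{equation}

\noindent{\bf Step 2}: The lower bound. Fix $y$ again, let $Z'$ be an independent copy of $Z$, and let $W=\sqrt{1-r^2}\,Z'-rZ$. Then $W$ is standard normal, $\Phi(h_Z)=\mathbb P(W<h\mid Z)$, and $\E[\He_j(Z)\mid W]=(-r)^j\He_j(W)$. Hence $\E\Phi(h_Z)=f$, and
$$\E[\Phi(h_Z)\He_j(Z)]=-(-r)^j\He_{j-1}(h)\,\varphi(h)\qquad(j\ge1).$$
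Thus $\E m_Z=m$, and the first Hermite coefficient of $m_Z$ vanishes because $\int r\,d\rho=0$. By Parseval's identity, the Cauchy--Schwarz inequality and \eqref{eq:mehler},
$$\Var(m_Z)=b^2\sum_{j\ge1}\frac1{(j+1)!}\Big(\int r^{j+1}\He_j(h)\,d\rho\Big)^2\le b^2\int r^2\,d\rho\int\Big(\frac{e^{\tau h^2}}{\sqrt{1-\tau^2}}-1\Big)d\rho.$$
Now $\int e^{h^2/2}d\rho=1/(b\sqrt{2\pi})\le1$ and $|\rho|\ge\varphi(s)$. H\"older's inequality gives
$$\int e^{\tau h^2}d\rho\le|\rho|^{1-2\tau}\le e^{\tau(s^2+\log2\pi)}|\rho|\le e^{2/25}|\rho|.$$
Since $e^{2/25}(1-25^{-2})^{-1/2}<9/8$ and $|\rho|\le2I(m)$, we get $\Var(m_Z)\le\frac{b^2}4I(m)\int r^2d\rho$. By \eqref{eq:taylor},
\begin{equation}\label{eq:lower}
\E I(m_Z)\ge I(m)-\frac{b^2}4\int r^2\,d\rho.
\end{equation}

Combining \eqref{eq:upper} and \eqref{eq:lower} gives $\int r^2d\rho\le3\int|\nabla r|^2d\rho+5\delta$. Multiply by $100/\ell^2$.
\end{proof}

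\noindent{\bf Remark}: If $0$ is a median of $g$ with respect to $\rho$, then $(\int g\,d\rho)^2\le\frac12|\rho|\int g^2d\rho$ by the Cauchy--Schwarz inequality. In that case the proposition gives
\begin{equation}\label{eq:median}
\int g^2\,d\rho\le6\int|\nabla g|^2\,d\rho+\frac{C\delta}{\ell^2}.
\end{equation}

\subsection{The direction of the half-space and a moment bound}

\begin{lemma}[Choice of the direction]\label{lem:direction}
Assume that $\delta\le I(m)$. There are $\omega\in\Sph^{n-1}$ and a locally Lipschitz function $\zeta:\R^n\to[0,1]$ such that $\int[\nu^E-\omega]^2d\sigma\le C\delta$ and, with $q=1-\la p,\omega\ra$,
\begin{equation}\label{eq:zeta}
\ell^2\int\big((1-\zeta)^2+|\nabla\zeta|^2\big)\,d\rho+\int_{\{\zeta>0\}}q\,d\rho\le C\delta.
\end{equation}
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:poincare} to $\cos(\la z,\xi\ra/\ell)$ and $\sin(\la z,\xi\ra/\ell)$. Add the two inequalities and integrate with respect to $d\gamma(z)$. By Lemma \ref{lem:xi},
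$$\frac1{|\rho|}\iint\Big(1-e^{-|\xi(y)-\xi(y')|^2/(2\ell^2)}\Big)d\rho(y)\,d\rho(y')\le\frac3{\ell^2}\int|D\xi|^2d\rho+\frac{C\delta}{\ell^2}\le\frac{C\delta}{\ell^2}.$$
The integrand on the left is at least $[\xi(y)-\xi(y')]^2/(3\ell^2)$. So some vector $e=\xi(y')$ satisfies $\int[\xi-e]^2d\rho\le C\delta$.

By Lemma \ref{lem:xi}, $\int[p-e]^2d\rho\le C\delta$. By \eqref{eq:slack}, the same holds with $\trho$ in place of $\rho$. Then \eqref{eq:fubini} and \eqref{eq:recover} give $\int[\nu^E-e]^2d\sigma\le C\delta$. Let $\omega$ be a unit vector nearest to $e$. Since $|\omega-e|\le|\nu^E-e|$, we have $[\omega-e]^2P\le C\delta$. Therefore
$$\int[\nu^E-\omega]^2\,d\sigma+\int[\xi-\omega]^2\,d\rho\le C\delta.$$

Set $\zeta=1-[\xi-\omega]/\ell$. Then $\ell|\nabla\zeta|\le|D\xi|$, and on $\{\zeta>0\}$,
$$q=\tfrac12|p-\omega|^2+\tfrac12(1-|p|^2)\le|p-\xi|^2+[\xi-\omega]^2+\tfrac12(1-|p|^2).$$
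Now \eqref{eq:zeta} follows from Lemma \ref{lem:xi} and \eqref{eq:slack}.
\end{proof}

The next lemma lets us pass from $\rho$ to $f\bmu$ without losing powers of $1+|s|$. Define
$$N(y)=1+|s|+|h(y)|,\qquad\text{so that}\quad N\ge1/\ell\ge1,\quad|\nabla N|\le k.$$

\begin{lemma}[Moment bound]\label{lem:moment}
If $\delta\le I(m)$, then $\displaystyle\int\frac{N^2f^2}{I(f)}\,d\bmu\le C\,I(m)$.
\end{lemma}

\begin{proof}
Recall that $s\le0$. On $\{h\le s/2\}$ we have $N\le3(1+|h|)$, so $Nf\le9I(f)$ by \eqref{eq:mills}. This set contributes at most $81|\rho|\le CI(m)$.

On $\{h>s/2\}$ put $z=h-s$. Then $|s|\le2z$ and $|h|\le z$. Hence
$$\frac{N^2f^2}{I(f)}\le C(1+3z)^2e^{z^2/2}\le C\varphi(s)(1+3z)^2e^{5z^2/2}\le C\,I(m)\,e^{3z^2}.$$
By Markov's inequality and the log-concavity of $\Phi$,
$$\bmu(h\ge s+1)\le\frac{\Phi(s)}{\Phi(s+1)}\le\frac{\Phi(0)}{\Phi(1)}<\Phi(1).$$
So $\bmu(h<s+1)\ge\Phi(-1)$. Since $h$ is $k$-Lipschitz, Theorem \ref{thm:known} (4) gives
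$$\bmu(h-s>2+t)\le\Phi(-t/k)\le e^{-24t^2}\qquad(t\ge0).$$
Thus $\int e^{3(h-s)_+^2}d\bmu\le C$, which completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $c_0\in(0,1)$ be a small universal constant, to be fixed in Step 3. Suppose first that $\delta>c_0\ell^2I(m)$. Then any half-space $H$ of mass $m$ works, because
$$\mu(E\Delta H)\le2m\le6\ell I(m),\qquad\int[\nu^E-\omega]^2d\sigma\le\ell^2I(m)+\delta.$$
We may therefore assume that $\delta\le c_0\ell^2I(m)$, so that
$$\ep:=\sqrt{I(m)\,\delta}\le\sqrt{c_0}\,m.$$
The constants below do not depend on $c_0$. Take $\omega$, $\zeta$ and $q$ from Lemma \ref{lem:direction}. That lemma gives \eqref{eq:normal}, and it remains to prove \eqref{eq:main}.

For each $y$, there is a unique $t(y)$ in the open interval $\{x_\omega:x\in\Omega\}$ such that the half-space $H^y=\{x_\omega>t(y)\}$ has $\mu^y(H^y)=f(y)$. The function $t(\cdot)$ is continuous. Let $t_0$ be a median of $t(\cdot)$ with respect to $\rho$, and let $H=\{x_\omega>t_0\}$. Then $0<\mu(H)<1$. Let $f_H,h_H,p_H,q_H$ be the functions associated with $H$ in the same way as $f,h,p,q$ are associated with $E$. Define
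$$\theta=\max\big\{-1,\min\{1,N(h_H-h)\}\big\}.$$
The sign of $\theta(y)$ is that of $t(y)-t_0$.

\medskip\noindent{\bf Step 1}: We claim that on $\{|\theta|<1\}$,
\begin{equation}\label{eq:compare}
\Big|\log\frac{f_H}f\Big|\le2|\theta|,\qquad\Big|\log\frac{1-f_H}{1-f}\Big|\le2|\theta|,\qquad|\nabla(h_H-h)|\le C\sqrt q.
\end{equation}
On this set $|h_H-h|=|\theta|/N\le1$. By \eqref{eq:mills}, $(\log\Phi)'(t)\le1+|t|$ for all $t$. This gives the first two bounds.

Next apply \eqref{eq:concave} to the concave function of Lemma \ref{lem:beta} (1) for the measure $\mu^y$, and also to $I$. With \eqref{eq:p} and Lemma \ref{lem:beta} (2), we obtain
$$I(f_H)\,q_H=\beta_{\mu^y}(H)\le e^2\beta_{\mu^y}(H^y)\le e^2\beta_{\mu^y}(E)=e^2I(f)\,q\le e^4I(f_H)\,q.$$
Since $|p-\omega|^2\le2q$ and $|p_H-\omega|^2\le2q_H$, the third bound follows.

\medskip\noindent{\bf Step 2}: Let $\psi=\zeta(1-|\theta|)$. We claim that
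\begin{equation}\label{eq:psi}
\int\big(1-\psi+|\nabla\psi|\big)f\,d\bmu\le C\ep.
\end{equation}
The function $g=\zeta\theta/(\ell N)$ takes values in $[-1,1]$ and has median $0$ with respect to $\rho$. On $\{|\theta|<1\}$ we have $\theta/N=h_H-h$, and $\nabla\theta=0$ a.e.\ on $\{|\theta|=1\}$. By Step 1,
$$|\nabla g|\le|\nabla\zeta|+C\ell^{-1}\zeta\sqrt q+k|g|\qquad\text{a.e.}$$
By \eqref{eq:median} and \eqref{eq:zeta}, $\int g^2d\rho\le18k^2\int g^2d\rho+C\delta/\ell^2$. Since $18k^2<1/2$, we conclude that
\begin{equation}\label{eq:theta}
\int\frac{\zeta^2\theta^2}{N^2}\,d\rho\le C\delta.
\end{equation}
Step 1 also gives $|\nabla\theta|\le CN\sqrt q+|\theta|$ a.e. Therefore
$$1-\psi+|\nabla\psi|\le(1-\zeta)+|\nabla\zeta|+2\zeta|\theta|+CN\zeta\sqrt q.$$
Using \eqref{eq:zeta}, \eqref{eq:theta} and $1/N\le\ell$, we get
$$\int\frac{(1-\psi+|\nabla\psi|)^2}{N^2}\,I(f)\,d\bmu\le C\delta.$$
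Now \eqref{eq:psi} follows from the Cauchy--Schwarz inequality and Lemma \ref{lem:moment}.

\medskip\noindent{\bf Step 3}: We claim that
\begin{equation}\label{eq:L1}
\int|f-f_H|\,d\bmu\le C\ep.
\end{equation}
The point is to bound the mass of $f_H\bmu$ on $\{\psi=0\}$. The measure $f_H\bmu/\mu(H)$ is the law of $aX+bG$ conditioned on $X\in H$. Because $H$ is convex, this law is $1$-uniformly log-concave by Theorem \ref{thm:known} (1). Let $\lambda$ be a median of $\psi$ under it. We have $f_H\le e^2f$ on $\{\psi>0\}$, and $\nabla\psi=0$ a.e.\ on $\{\psi=0\}$. By Theorem \ref{thm:known} (4) and \eqref{eq:psi},
\begin{equation}\label{eq:cheeger}
\int|\psi-\lambda|\,f_H\,d\bmu\le2\int|\nabla\psi|\,f_H\,d\bmu\le C\ep.
\end{equation}
On the other hand, by \eqref{eq:compare} and \eqref{eq:psi},
$$\int_{\{\psi\ge1/2\}}f_H\,d\bmu\ge e^{-2}\int_{\{\psi\ge1/2\}}f\,d\bmu\ge e^{-2}(m-C\ep).$$
If $\lambda<1/4$, these two inequalities give $m\le C\ep\le C\sqrt{c_0}\,m$. We fix $c_0$ so small that this is impossible. Then $\lambda\ge1/4$, and \eqref{eq:cheeger} yields $\int_{\{\psi=0\}}f_H\,d\bmu\le C\ep$.

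By \eqref{eq:psi}, also $\int_{\{\psi=0\}}f\,d\bmu\le C\ep$. On $\{\psi>0\}$, \eqref{eq:compare} gives $|f-f_H|\le C|\theta|f\le C(1-\psi)f$. One more use of \eqref{eq:psi} proves \eqref{eq:L1}.

\medskip\noindent{\bf Step 4}: We return to the sets. The half-spaces $H$ and $H^y$ are nested, so $\mu^y(H\Delta H^y)=|f-f_H|$. By Lemma \ref{lem:beta} (2) and \eqref{eq:p},
$$\mu^y(E\Delta H^y)\le\min\big\{2f,\ 4I(f)\sqrt q\big\}.$$
Integrating with respect to $\bmu$, we obtain
$$\mu(E\Delta H)\le\int|f-f_H|\,d\bmu+2\int_{\{\zeta=0\}}f\,d\bmu+4\int_{\{\zeta>0\}}\sqrt q\,d\rho\le C\ep.$$
The three terms were bounded by \eqref{eq:L1}, by \eqref{eq:psi}, and by \eqref{eq:zeta} with the Cauchy--Schwarz inequality. Finally, translate $H$ so that its mass becomes $m$. This changes $H$ by a set of measure $|\mu(H)-m|\le\mu(E\Delta H)$, and \eqref{eq:main} follows. \qed

\medskip\noindent{\bf Remark}: For $\mu=\gamma$, the divergence theorem gives $\int_Ex\,d\gamma=\int\nu^Ed\sigma$. Since $|\nu^E-\omega|\le2[\nu^E-\omega]/\ell$, inequality \eqref{eq:normal} implies
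$$I(m)-\Big|\int_Ex\,d\gamma\Big|\le\frac12\int|\nu^E-\omega|^2d\sigma\le C(1+s^2)\,\delta.$$
This recovers the main theorem of \cite{BBJ}, apart from the numerical constant.

\section{The Stability Constant for Anisotropic Gaussian Measures}\label{sec:aniso}

By scaling and by passing to the complement, we assume that $\lambda_1=1$ and $m=\Phi(s)\le1/2$. We keep the notation $\ell$ and $[\,\cdot\,]$. Let $F=\sqrt A\,E$, and let $\sigma$ be the boundary measure of $F$ with respect to $\gamma$. The change of variables formula (see \cite{Yeh}, Section 2.3) reads
\begin{equation}\label{eq:change}
\gamma_A(E)=\gamma(F),\qquad P_{\gamma_A}(E)=\int|\sqrt A\,\nu^F|\,d\sigma.
\end{equation}
The map $\sqrt A$ sends each half-space in $\mathcal M(A,m)$ to itself.

If $H,H'$ are half-spaces of $\gamma$-mass $m$ whose normals make an angle $\vartheta\in[0,\pi]$, then
\begin{equation}\label{eq:angle}
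\gamma(H\Delta H')=\frac1\pi\int_0^\vartheta\exp\Big(-\frac{s^2}{1+\cos t}\Big)dt\le\sqrt{\frac2\pi}\,\vartheta\,I(m).
\end{equation}
This classical formula holds because the derivative of the bivariate normal distribution function with respect to the correlation is the bivariate normal density.

\subsection{Two examples}

\begin{example}\label{ex:two}
Let $e_1$ be a unit eigenvector for $\lambda_1$, and choose $t$ so that $E=\{|\la x,e_1\ra|>t\}$ has $\gamma_A$-mass $m$. By the concavity of $I$ and by \eqref{eq:taylor} with $v=0$,
$$\delta_{\gamma_A}(E)=2I(m/2)-I(m)\le I(m)-mI'(m)\le\frac{m^2}{I(m)}.$$
Any open half-space $H$ of mass $m\le1/2$ is disjoint from $-H$. Since $E=-E$, we have $\gamma_A(E\cap H)\le m/2$, and so $\gamma_A(E\Delta H)\ge m$. Hence
$$\gamma_A(E\Delta H)^2\ge I(m)\,\delta_{\gamma_A}(E).$$
Thus the factor $I(m)$ in \eqref{eq:main} is optimal, and $K(A,m)\le1/I(m)$.
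\end{example}

\begin{example}\label{ex:tilt}
Suppose that $\lambda_2$ exists, with unit eigenvector $e_2$. Let $F$ be the half-space of $\gamma$-mass $m$ with normal $e_1\cos\vartheta+e_2\sin\vartheta$, and let $E=A^{-1/2}F$. By \eqref{eq:change} and \eqref{eq:angle}, as $\vartheta\to0^+$,
$$\delta_{\gamma_A}(E)=I(m)\Big(\sqrt{1+(\lambda_2-1)\sin^2\vartheta}-1\Big),\qquad\min_{H\in\mathcal M(A,m)}\gamma_A(E\Delta H)\sim\sqrt{\frac2\pi}\,\vartheta\,I(m).$$
Hence $K(A,m)\le\pi(\lambda_2-1)/(4I(m))$.
\end{example}

\subsection{Proof of Theorem \ref{thm:aniso}}

If $g(A)\ge1/2$, the upper bound follows from Example \ref{ex:two}. Otherwise $\lambda_2<2$, so $\lambda_2-1\le2g(A)$, and it follows from Example \ref{ex:tilt}.

For the lower bound, we may assume that $\delta=\delta_{\gamma_A}(E)$ is finite. Let $\Pi$ be the orthogonal projection onto $\ker(A-1)^\perp$. For unit vectors $\nu$,
$$|\sqrt A\,\nu|\ge\sqrt{1+g(A)|\Pi\nu|^2}\ge1+\tfrac13g(A)|\Pi\nu|^2.$$
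By \eqref{eq:change},
$$\delta_\gamma(F)+\frac{g(A)}3\int|\Pi\nu^F|^2\,d\sigma\le\delta.$$
Let $H$, with normal $\omega$, be the half-space that Theorem \ref{thm:main} gives for $F$ and $\gamma$. We have $[\Pi\omega]\le[\nu^F-\omega]+|\Pi\nu^F|$ and $|\sigma|\ge I(m)$. Thus \eqref{eq:normal} implies
$$g(A)\,I(m)\,[\Pi\omega]^2\le C\delta.$$
There is $H'\in\mathcal M(A,m)$ whose normal makes an angle at most $\frac\pi2|\Pi\omega|$ with $\omega$. By \eqref{eq:angle} and the bound $\gamma(H\Delta H')\le2m\le6\ell I(m)$, we get $\gamma(H\Delta H')\le CI(m)[\Pi\omega]$. Together with \eqref{eq:main},
$$\gamma_A(E\Delta H')^2=\gamma(F\Delta H')^2\le CI(m)\,\delta+CI(m)^2[\Pi\omega]^2\le\frac{C\,I(m)}{g(A)}\,\delta.$$
This proves the theorem. \qed

\section{Stability on Weighted Riemannian Manifolds}\label{sec:manifold}

Like Cavalletti--Maggi--Mondino \cite{CMM} and Mai--Ohta \cite{MO}, we use Klartag's needle decomposition. In \cite{MO} the needles are aligned with each other through a reverse Poincar\'e inequality. We align them by applying the isoperimetric inequality a second time, to the superlevel sets of the guiding function.

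\subsection{A one-dimensional lemma}

\begin{lemma}\label{lem:needle}
Let $\eta=e^{-W}dt$ be a probability measure on an open interval, with $W$ smooth and $W''\ge1$. For $v\in(0,1)$, let $J(v)$ be the density of $\eta$ at the point $t$ with $\eta((t,\infty))=v$, and set $J(0)=J(1)=0$. Suppose that some set of mass $m\in(0,1)$ has perimeter at most $I(m)+\delta$. Then for all $v\in[0,1]$,
$$J(v)\le I(m)+I'(m)(v-m)-\tfrac12(v-m)^2+C(m)\,\delta.$$
\end{lemma}

\begin{proof}
On $(0,1)$ we have $JJ''=-W''\le-1$, so $J$ is concave. The function $w=J-I$ is nonnegative by the Bakry--Ledoux inequality, and
$$w''\le\frac1I-\frac1J\le\frac w{I^2}.$$
For a log-concave measure on the line, the least perimeter at a given mass is attained by a half-line (\cite{Bob96}, Proposition 2.1; see also \cite{MO}, Lemma 3.1). Hence $\min\{w(m),w(1-m)\}\le\delta$.

Let $m_0=\min\{m,1-m\}$. Fix $r\in(0,m_0/2)$ with $2I(r)\le m_0^2/8$, and let $L=1/I(r/2)$. Then $w''\le L^2w$ on $[r/2,1-r/2]$. For $r\le v\le v'\le1-r$, the maximum principle on $[v,1-r/2]$ gives
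$$w(v')\ge w(v)\,\frac{\sinh(L(1-r/2-v'))}{\sinh(L(1-r/2-v))}\ge w(v)\,\frac{\sinh(Lr/2)}{\sinh L}.$$
The same lower bound holds for $r\le v'\le v\le1-r$, by working on $[r/2,v]$. Therefore $w\le C(m)\delta$ on $[r,1-r]$.

For $v\notin[r,1-r]$ we have $|v-m|\ge m_0/2$, and \eqref{eq:concave} gives
$$J(v)\le2\max\{J(r),J(1-r)\}\le2I(r)+C(m)\delta\le\tfrac12(v-m)^2+C(m)\delta.$$
Thus $J(v)\le I(v)+\frac12(v-m)^2+C(m)\delta$ for all $v$. Since $I''\le-2$, we also have $I(v)\le I(m)+I'(m)(v-m)-(v-m)^2$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:manifold}}

We may assume that $\delta=P_\mu(E)-I(m)$ is finite. The measure $\mu$ has Gaussian concentration, hence a finite first moment. We apply \cite{Kla}, Theorems 1.4 and 1.5, to the nowhere vanishing function $\chi_E-m$. They give a partition of a set of full measure into geodesic arcs $X_\alpha$, called needles, and a disintegration $\mu=\int\mu_\alpha\,dQ(\alpha)$ into probability measures on the needles, with the following properties.
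\begin{enumerate}
\item[(i)] Two points $x,x'$ of that set lie on the same needle if and only if $|u(x)-u(x')|=\operatorname{dist}(x,x')$. The union of a $Q$-measurable family of needles is measurable.
\item[(ii)] For a.e.\ $\alpha$, the function $u$ maps $X_\alpha$ isometrically onto an open interval. In this coordinate $\mu_\alpha=e^{-W_\alpha}dt$, with $W_\alpha$ smooth and $W_\alpha''\ge1$.
\item[(iii)] For a.e.\ $\alpha$, $\mu_\alpha(E)=m$.
\end{enumerate}
By (ii) the law of $u$ has no atoms, so the number $t$ in the statement exists.

Choose Lipschitz functions $g_j\to\chi_E$ in $L^1(\mu)$ with $\int|\nabla g_j|\,d\mu\to P_\mu(E)$. After passing to a subsequence, $g_j\to\chi_E$ in $L^1(\mu_\alpha)$ for a.e.\ $\alpha$. Set $\delta_\alpha=\liminf_j\int|\nabla g_j|\,d\mu_\alpha-I(m)$. Lower semicontinuity of the perimeter and Fatou's lemma give
$$I(m)\le P_{\mu_\alpha}(E)\le I(m)+\delta_\alpha,\qquad\int\delta_\alpha\,dQ\le\delta.$$

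\noindent{\bf Step 1}: Let $U_\alpha$ and $L_\alpha$ be the upper and lower half-lines of mass $m$ in $X_\alpha$. We claim that
\begin{equation}\label{eq:halfline}
\mu_\alpha(E\Delta U_\alpha)^2\le C\delta_\alpha\qquad\text{for a.e. }\alpha.
\end{equation}
By Kantorovich duality (\cite{Vil}, Theorem 5.10), there is a coupling of $(\chi_E-m)_+\mu$ and $(\chi_E-m)_-\mu$ concentrated on pairs with $u(x)-u(x')=\operatorname{dist}(x,x')$. By (i), it moves mass within needles, in the direction of decreasing $u$. Therefore $\int_{S\cap\{u>\tau\}}(\chi_E-m)\,d\mu\ge0$ for every $\tau\in\R$ and every measurable union $S$ of needles. Using rational $\tau$ and continuity, we find that for a.e.\ $\alpha$,
$$\mu_\alpha(E\cap\{u>\tau\})\ge m\,\mu_\alpha(u>\tau)\qquad\text{for all }\tau.$$
It follows that $\mu_\alpha(E\cap U_\alpha)\ge m^2\ge\mu_\alpha(E\cap L_\alpha)$. So $E$ is at least as close to $U_\alpha$ as to $L_\alpha$, and \eqref{eq:halfline} follows from Theorem \ref{thm:main} with $n=1$.

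\medskip\noindent{\bf Step 2}: Let $v_\alpha(\tau)=\mu_\alpha(u>\tau)$ and $v(\tau)=\mu(u>\tau)=\int v_\alpha(\tau)\,dQ$. Let $J_\alpha$ be the function of Lemma \ref{lem:needle} for $\mu_\alpha$. The set $\{u>\tau-r\}$ contains the $r$-neighborhood of $\{u>\tau\}$. Hence the Bakry--Ledoux inequality on $M$ \cite{BL} gives, for a.e.\ $\tau$,
$$I(v(\tau))\le-v'(\tau)=\int J_\alpha(v_\alpha(\tau))\,dQ.$$
By Lemma \ref{lem:needle},
$$I(v(\tau))\le I(m)+I'(m)(v(\tau)-m)-\frac12\int(v_\alpha(\tau)-m)^2\,dQ+C(m)\,\delta.$$
Both sides are continuous in $\tau$, so this holds at $\tau=t$, where $v(t)=m$. We obtain
$$\int(v_\alpha(t)-m)^2\,dQ\le C(m)\,\delta.$$
Since $\mu_\alpha(U_\alpha\Delta\{u>t\})=|v_\alpha(t)-m|$, this estimate and \eqref{eq:halfline} give
$$\mu(E\Delta\{u>t\})\le\int\big(C\sqrt{\delta_\alpha}+|v_\alpha(t)-m|\big)\,dQ\le C(m)\sqrt\delta,$$
as claimed. \qed

\end{document}
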